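\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,mathtools,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ome}{\Omega_{\mathrm e}}
\newcommand{\Omf}{\Omega_{\mathrm f}}
\newcommand{\Gac}{\Gamma_{\mathrm c}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Of}{\mathcal O_{\mathrm f}}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\ee}{\mathrm e}
\newcommand{\ff}{\mathrm f}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\ww}{\overline w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
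\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\title{On the global stability of undamped nonlinear elastic bodies immersed in a viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finitely many hyperelastic bodies of arbitrary smooth shape moving freely in a Navier-Stokes fluid. The bodies obey the equations of quasilinear elastodynamics, may be anisotropic, and have no damping of any kind. The fluid is either compressible, in a bounded container or in $\R^3$, or incompressible in~$\R^3$. We prove that small data generate a unique global solution of the moving interface problem, and that each body comes to rest in a rigidly displaced copy of its reference configuration. In a container the decay is faster than any power of time. In $\R^3$ the velocity decays in $L^2$ at the optimal rate~$t^{-3/4}$. In the one remaining setting, an incompressible fluid in a rigid container, the corresponding statement is false.
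\end{abstract}

\noindent{\em Mathematics Subject Classification\/}: 35R35, 35Q30, 74F10, 74B20, 35B40

\noindent{\em Keywords\/}: Navier-Stokes equations, fluid-structure interaction, nonlinear elastodynamics, global solutions, optimal decay

\section{Introduction}

This paper asks whether the viscosity of a fluid is enough, by itself, to keep an immersed elastic body regular for all time and to bring it to rest. Let $\Omega$ be $\R^3$ or a smooth bounded domain in~$\R^3$. The reference configurations of the bodies are finitely many smooth bounded domains $\Omega_i$ with disjoint closures contained in~$\Omega$. We set
\[
\Ome\coloneqq\bigcup_i\Omega_i,\qquad \Omf\coloneqq\Omega\setminus\overline{\Ome},\qquad \Gac\coloneqq\p\Ome,
\]
and we assume that $\Omf$ is connected. A particle of either medium with label $x$ has position $\eta(x,t)=x+w(x,t)$ and velocity $v=\eta_t$, and we write $J\coloneqq\det\na\eta$.

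The $i$-th body has a constant reference density $\rho_i>0$ and satisfies
\[
\rho_i\eta_{tt}=\dv\Sigma,\qquad \Sigma\coloneqq DW_i(\na\eta)\qquad\text{in }\Omega_i .
\]
The stored energy $W_i$ is smooth near $SO(3)$. It is frame indifferent and has a stable natural state, that is,
\begin{equation}\label{W}
W_i(RF)=W_i(F),\qquad W_i(I)=0,\qquad DW_i(I)=0,\qquad D^2W_i(I)H:H\ge c\,|\sym H|^2
\end{equation}
for $R\in SO(3)$ and some $c>0$. The Saint Venant-Kirchhoff material is one example. Neither isotropy nor a null condition is required.

In $\eta(\Omf,t)$ the Eulerian density, velocity, and pressure of the fluid solve
\[
\varrho(u_t+u\cdot\na u)-\dv\mathbb S(\na u)+\na p=0,\qquad \varrho_t+\dv(\varrho u)=0,
\]
where $\mathbb S(H)\coloneqq2\mu\sym H+\mu'(\tr H)I$, with $\mu>0$ and $2\mu+3\mu'>0$. The fluid is either \emph{incompressible}, with $\varrho=\rho_\ff>0$, or \emph{compressible}, with a smooth pressure law $p=p(\varrho)$ such that $p(\rho_\ff)=0$ and $p'(\rho_\ff)>0$. An ambient pressure $\bar p$ is reduced to this normalization by adding the null Lagrangian $\bar p(\det F-1)$ to~$W_i$. We label the fluid particles so that $\varrho\circ\eta=\rho_\ff/J$. Thus $\eta(0)$ encodes the initial density and need not be the identity. In a container this means that the fluid has the same mass as in the rest state.

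Both fluids can be written in one form. In the incompressible case let $\beta\coloneqq0$ and $\Phi(J)\coloneqq J-1$. In the compressible case define $\beta>0$ and a smooth function $\Phi$ near $1$ by
\[
\frac1\beta=\rho_\ff\,p'(\rho_\ff),\qquad \Phi(J)^2=-2\beta\int_1^Jp(\rho_\ff/s)\,\dd s,\qquad \Phi'(1)=1 .
\]
In both cases we define $q$ by $p\circ\eta=\Phi'(J)q$, and we set
\[
a(F)\coloneqq\Phi'(\det F)\cof F,\qquad B(F)H\coloneqq\mathbb S(HF^{-1})\cof F .
\]
Quantities which belong to one medium, such as $\Sigma$, $B$, and $q$, are extended by zero to the other. Let $\rho$ equal $\rho_i$ in $\Omega_i$ and $\rho_\ff$ in~$\Omf$. The problem then reads
\begin{equation}\label{sys}
\begin{aligned}
\rho\eta_{tt}&=\dv\bigl(\Sigma+B(\na\eta)\na v-q\,a(\na\eta)\bigr)&&\text{in }\Omega,\\
\beta q+\Phi(J)&=0&&\text{in }\Omf,
\end{aligned}
\end{equation}
with $w\in H^1_0(\Omega)$. The first equation holds in the sense of distributions in $\Omega$, so it includes the balance of tractions on~$\Gac$. The condition $w\in H_0^1(\Omega)$ expresses the no-slip conditions on $\Gac$ and~$\p\Omega$.

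We write $\|\cdot\|_k$ for the norm of $\HH^k\coloneqq H^k(\Ome\cup\Omf)$, and $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and the inner product of~$L^2$. A subscript $\ee$ or $\ff$ restricts a norm to $\Ome$ or~$\Omf$. Let
\[
V\coloneqq H^1_0(\Omega)\cap\HH^3,\qquad Q\coloneqq\{q\in L^6(\Omf)\colon\na q\in H^1(\Omf)\}.
\]
A \emph{smooth solution} is a solution for which $t\mapsto(w,q)$ is $C^\infty$ with values in $V\times Q$. The initial data $(w,v)|_{t=0}=(w_0,w_1)$ are \emph{compatible} if they extend to sequences $w_j\in V$, $q_j\in Q$, $j\ge0$, which satisfy \eqref{sys} and all its time derivatives at $t=0$ when substituted for $\p_t^jw$ and~$\p_t^jq$. This is necessary for a smooth solution to exist, and it holds, for instance, if $w_0,w_1\in C_c^\infty(\Ome)$. We measure the data by
\[
\kappa_n\coloneqq\|\na w_0\|_2+\sum_{j=0}^n\bigl(\|w_{j+1}\|_3+\|q_j\|_Q\bigr).
\]
In $\R^3$ we also need a norm for the low frequencies. Let $P_r$ be the Fourier projection onto the ball of radius $r$, let $\mathbb P$ be the Leray projection, and put $|U|_\flat\coloneqq\sup_{0<r\le1}r^{-3/2}\|P_rU\|$. This is at most $C\|U\|_{L^1}$. We consider three cases:
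\begin{itemize}
\item[(a)] the fluid is compressible and $\Omega$ is bounded, with $\kappa_\flat\coloneqq0$;
\item[(b)] the fluid is compressible and $\Omega=\R^3$, with $\kappa_\flat\coloneqq|w_1|_\flat+|q_0|_\flat$;
\item[(c)] the fluid is incompressible and $\Omega=\R^3$, with $\kappa_\flat\coloneqq|\mathbb Pw_1|_\flat$.
\end{itemize}

\begin{thm}[Global existence and decay without damping]\label{T01}
In each of the cases {\rm(a)--(c)} there exist $\eps_0,C>0$ with the following property. If the data are compatible and
\[
\kappa_{18}+\kappa_\flat\le\eps
\]
for some $\eps\in(0,\eps_0]$, then \eqref{sys} has a unique smooth solution on $[0,\infty)$. For $t\geq0$ it satisfies
\begin{align}
\|v(t)\|_3+\|q(t)\|_Q+\beta\|q(t)\|+\|\na\eta(t)^T\na\eta(t)-I\|_{2,\ee}&\le C\eps(1+t)^{-3/4},\label{dec1}\\
\|\eta(t)-\eta_\infty\|_{L^\infty}+\|\na\eta(t)-\na\eta_\infty\|_2&\le C\eps(1+t)^{-1/4},\label{dec2}
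\end{align}
where $\eta_\infty$ preserves volume and is a rigid motion on each~$\Omega_i$.

In case {\rm(a)}, the left-hand sides of \eqref{dec1} and \eqref{dec2} are $O(t^{-j})$ as $t\to\infty$, for every~$j$. In cases {\rm(b)} and {\rm(c)}, the rate in \eqref{dec1} is optimal: if $w_1\in L^1$ and $\int\rho w_1\ne0$, then $\liminf_{t\to\infty}t^{3/4}\|v(t)\|>0$.
\end{thm}

In particular, $\eta(t)$ remains a bi-Lipschitz homeomorphism of $\Omega$, so that no contact occurs. We have not tried to minimize the number of time derivatives in the smallness condition.

The fourth case, an incompressible fluid in a rigid container, cannot be added to the theorem. Indeed, take an isotropic ball concentric with a spherical container, and nonzero radial data supported inside the ball. A unique solution must be radial. Incompressibility then keeps the fluid at rest, so the energy is conserved and \eqref{dec1} fails. These are nonlinear versions of the pressure waves of \cite{AT,D}.

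Our starting point is the work of Kukavica and O\.za\'nski \cite{KO2}. They obtained global a~priori estimates and convergence to a translate of the rest state for a flat layer governed by $w_{tt}-\Delta w+\alpha w_t=0$, with $\alpha>0$. Without the term $\alpha w_t$ there is no dissipation in the solid. For a quasilinear solid, moreover, boundedness alone does not close the estimates. The energy inequality contains the factor $\|\na v\|_{L^\infty(\Ome)}$, which has to be integrable in time, and small nonlinear waves which do not decay may form shocks.

The first difficulty is thus to transfer dissipation from the fluid to the bodies. We do this without using traces on~$\Gac$. A time derivative of $\eta$, cut off \emph{inside the fluid}, solves an elastic wave equation in all of~$\R^3$. Its source is bounded in $H^{-1}$ by the viscous dissipation and the nearby pressure. The Radon transform turns this equation into a family of one-dimensional wave systems, as in \cite{LP}, and a Morawetz-type multiplier then gives an estimate at exactly the $H^{-1}$ level. Neither the shape nor the anisotropy of the body plays a role. The estimate loses two time derivatives. We compensate for this by pairing a bounded high-order energy with a decaying low-order one, in the spirit of~\cite{GT}.

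The second difficulty is the average of the pressure, which was singled out in \cite{KO1,KO2} and was controlled in \cite{IKO} by placing a vacuum bubble in the fluid. We show that compressibility, or an unbounded fluid region, gives control of its time derivatives by the dissipation; see Section~\ref{sec_pressure}. This step is false in the fourth case.

The third difficulty is spatial regularity. We differentiate the nonlinear system only in time, and we never use more than three spatial derivatives. These are recovered from an ODE in a Banach space for the interface velocity and the pressure rate, which is exponentially stable up to finitely many modes. In $\R^3$ the decay rate is then obtained by Schonbek's Fourier splitting~\cite{S}.

Local well-posedness for an incompressible fluid is due to Coutand and Shkoller, for both linear \cite{CS1} and quasilinear \cite{CS2} elasticity; see also \cite{BGT,RV}. For a compressible fluid see \cite{BG1,BG2,KLT,KT}. Global small-data results with damping in the solid or on the interface were obtained in \cite{IKLT1,IKLT2,IKO,KO1,KO2}, and in \cite{QY} for a nonlinear solid. Coutand \cite{C} removed the damping for the linear wave equation and a nearly flat periodic interface. For the linear heat-wave system with a fixed interface, polynomial decay with a loss of derivatives is known from \cite{ALT,Du,ZZ}. For a \emph{rigid} body in an incompressible fluid filling $\R^3$, decay and convergence to a final position were proved in~\cite{EMT}. We are not aware of a published global existence theorem for smooth solutions in any of the cases (a)--(c).

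The paper is organized as follows. Section~\ref{sec_prelim} collects estimates of the coefficients, the energy identities, elliptic bounds, and the ODE lemma. Theorem~\ref{T01} is proved in Section~\ref{sec_main}, using the local solutions constructed in Section~\ref{sec_local}.

\section{Preliminary results}\label{sec_prelim}

Constants may depend on the domains, the constitutive laws, and the number of time derivatives involved, but not on time. We write $f\lec g$ for $f\le Cg$, and $f\sim g$ for $f\lec g\lec f$. We abbreviate $f^{(k)}\coloneqq\p_t^kf$. From now on $p$ denotes a generic scalar function on $\Omf$, and $\|p\|_*$ is its norm in $L^2+L^6$. In Sections~\ref{sec_prelim} and~\ref{sec_local} we allow all four cases.

\subsection{Estimates of the coefficients}

The space $\HH^2$ is an algebra contained in $L^\infty$. Also $Q\subset L^\infty$, and
\begin{equation}\label{prod0}
\|pg\|_2\lec\|p\|_Q\|g\|_2,\qquad\|pg\|\lec\|p\|_*\|g\|_2,\qquad|\ip pg|\lec\|p\|_*\|g\|_{L^1\cap L^2}.
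\end{equation}
Let $\xi-\mathrm{id}$ be a smooth function of time with values in $V$, such that
\begin{equation}\label{gam}
\|\na\xi-I\|_2\le\gamma .
\end{equation}
Here $\gamma>0$ is a small constant, which does not depend on the number of time derivatives. Set $A\coloneqq D^2W_i(\na\xi)$ in $\Omega_i$, and $B\coloneqq B(\na\xi)$, $a\coloneqq a(\na\xi)$ in~$\Omf$. Let $A_0$ and $B_0$ correspond to $\xi=\mathrm{id}$. Then
\begin{equation}\label{coef}
\|A-A_0\|_2+\|B-B_0\|_2+\|a-I\|_{2,\ff}\lec\gamma .
\end{equation}
By \eqref{W} and Korn's inequalities in $\Omf$ and in $\Omega$, every $z\in H^1_0(\Omega)$ satisfies
\begin{equation}\label{korn}
\|z\|_{L^6(\Omf)}^2\lec\|\na z\|_\ff^2\lec\ip{B\na z}{\na z},\qquad
\ip{A\na z}{\na z}+\delta\|\na z\|_\ff^2\ge\Bigl(\frac\delta C-C\gamma\Bigr)\|\na z\|^2
\end{equation}
for $\delta\in(0,1]$. If $\Omf$ is an exterior domain, Korn's inequality in $\Omf$ follows from the one in $\R^3$, since $z|_{\Omf}$ can be extended into the bodies with control of its symmetric gradient.

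Next, if $p\in L^2+L^6$ is extended by zero and $\dv(pa)=f+\dv G$ in $\Omega$, then
\begin{equation}\label{necas}
\|p\|_*\lec\|f\|+\|G\| .
\end{equation}
By \eqref{prod0} and \eqref{coef} it suffices to check this for $a=I$. In $\R^3$ we have $p=\Delta^{-1}\dv(f+\dv G)$. In a bounded domain we use Ne\v cas' inequality and the fact that $p=0$ in~$\Ome$.

We note that in $\R^3$ such an equation may be tested with any $\phi\in H^1$ for which $p\,a:\na\phi$ is integrable. Indeed, cutting $\phi$ off at radius $R$ changes the pressure term by a commutator which is at most $C\|p1_{|x|>R}\|_*\|\phi\|$.

\subsection{The differentiated system}

Given $\xi$ as above, consider a smooth solution of the linear system
\begin{equation}\label{lin}
\rho\eta_{tt}=\dv(\Sigma+B\na v-qa),\qquad\Sigma_t=A\na v,\qquad\beta q_t+a:\na v=0,\qquad v=\eta_t .
\end{equation}
A solution of \eqref{sys} solves \eqref{lin} with $\xi=\eta$. For $k\ge1$ we obtain
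\begin{equation}\label{lev}
\begin{gathered}
\rho\eta^{(k+2)}=\dv\TT_k,\qquad\TT_k\coloneqq A\na\eta^{(k)}+B\na\eta^{(k+1)}-q^{(k)}a+G_k+K_k,\\
\beta q^{(k+1)}+a:\na\eta^{(k+1)}+g_k=0,
\end{gathered}
\end{equation}
where $g_0\coloneqq0$ and
\begin{gather*}
G_k\coloneqq\sum_{j=1}^{k-1}\binom{k-1}jA^{(j)}\na\eta^{(k-j)},\qquad
g_k\coloneqq\sum_{j=1}^k\binom kja^{(j)}:\na\eta^{(k+1-j)},\\
K_k\coloneqq\sum_{j=1}^k\binom kj\bigl(B^{(j)}\na\eta^{(k+1-j)}-q^{(k-j)}a^{(j)}\bigr).
\end{gather*}
Here $G_k$ is supported in the solid, and $K_k$ and $g_k$ in the fluid. We test \eqref{lev} with $\eta^{(k+1)}$ and integrate by parts in time in the terms containing $G_k$ and~$g_k$. Since $A$ is symmetric, this gives
\begin{equation}\label{enid}
I_k'+\ip{B\na\eta^{(k+1)}}{\na\eta^{(k+1)}}
=\ip{\tfrac12A_t\na\eta^{(k)}+\p_tG_k}{\na\eta^{(k)}}-\ip{K_k}{\na\eta^{(k+1)}}+\ip{q^{(k-1)}}{\p_tg_k},
\end{equation}
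where
\[
I_k\coloneqq\frac12\|\rho^{1/2}\eta^{(k+1)}\|^2+\frac12\ip{A\na\eta^{(k)}}{\na\eta^{(k)}}+\frac\beta2\|q^{(k)}\|^2+\ip{G_k}{\na\eta^{(k)}}+\ip{q^{(k-1)}}{g_k}.
\]
Terms with the factor $\beta$ are always omitted when $\beta=0$.

We use the energies
\[
e_0\coloneqq\|v\|^2+\|\Sigma\|^2+\beta\|q\|^2,\qquad e_k\coloneqq\|\eta^{(k+1)}\|^2+\|\na\eta^{(k)}\|^2\quad(k\ge1),
\]
and their sums $X_n\coloneqq e_1+\dots+e_n$ and $E_n\coloneqq e_0+X_n$. The viscous dissipation and the higher norms are
\[
D_n\coloneqq\sum_{k=1}^{n+1}\|\na\eta^{(k)}\|_\ff^2,\qquad
S_n\coloneqq\sum_{k=1}^n\|\na\eta^{(k)}\|_{2,\ee}+\sum_{k=0}^n\bigl(\|\na\eta^{(k+1)}\|_{2,\ff}+\|q^{(k)}\|_Q\bigr).
\]
We write $X_n[\xi]$, $D_n[\xi]$, and $S_n[\xi]$ for the same expressions with $\xi$ in place of $\eta$ and without~$q$.

Fix $n\ge1$ and let
\[
\ell(n)\coloneqq\lfloor n/2\rfloor+1,\qquad S\coloneqq S_{\ell(n)}+S_{\ell(n)}[\xi],\qquad\mathcal N^2\coloneqq X_n+X_n[\xi]+\|\Sigma\|^2 .
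\]
For $1\le k\le n$, and with constants depending on an upper bound for $S$, we have
\begin{equation}\label{prod}
\begin{aligned}
&\|G_k\|+\|\p_tG_k\|+\|A_t\na\eta^{(k)}\|+\|K_k\|\lec S\mathcal N,\qquad\|q^{(k-1)}\|_*\lec\mathcal N,\\
&\|g_k\|_{L^1\cap L^2}\lec S(D_{n-1}+D_{n-1}[\xi])^{1/2},\qquad\|\p_tg_k\|_{L^1\cap L^2}\lec S(D_n+D_n[\xi])^{1/2}.
\end{aligned}
\end{equation}
To see this, give the weight $j\ge1$ to $\na\xi^{(j)}$, $\na\eta^{(j)}$, and~$q^{(j-1)}$. Each commutator is a sum of products of a bounded function of $\na\xi$ and at least two such factors, at most one of which is a pressure. The total weight is at most $n+2$ for $\p_tg_k$, and at most $n+1$ otherwise. Hence a factor of largest weight has weight at most $n+1$ or $n$, respectively. We estimate it in $L^2$, or in $\|\cdot\|_*$ if it is a pressure. Every other factor has weight at most $\ell(n)$, and is estimated in $\HH^2$ or $Q$ by~$S$. The bound on $q^{(k-1)}$ follows by induction on $k$, by applying \eqref{necas} to \eqref{lin} and \eqref{lev}, since $K_{k-1}$ contains only $q,\dots,q^{(k-2)}$.

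\subsection{Elliptic estimates}

\begin{lem}\label{L_ell}
Assume \eqref{gam}. Let $s\in\{0,2\}$, and set $Q_0\coloneqq L^2+L^6$ and $Q_2\coloneqq Q$. Let $\zeta\in H^{s+1/2}(\Gac)$, $f\in\HH^{s/2}$, $G\in\HH^s$, and $h\in H^s(\Omf)$, where the last space is replaced by $H^s\cap L^1$ if $\beta=0$. Then the problem
\begin{gather*}
\dv(A\na y+B\na u-pa+G)-u=f\ \text{ in }\Omega,\qquad y=\zeta\ \text{ on }\Gac,\qquad u=0\ \text{ on }\p\Omega,\\
p=h\ \text{ if }\beta>0,\qquad a:\na u=h\ \text{ if }\beta=0,
\end{gather*}
has a unique solution $(y,u,p)\in H^{s+1}(\Ome)\times H^{s+1}(\Omf)\times Q_s$. The solution operator is uniformly bounded and depends smoothly on $\na\xi-I\in\HH^2$.
\end{lem}

\begin{proof}
By \eqref{prod0}, \eqref{coef}, and a Neumann series, we may take $\xi=\mathrm{id}$. The problem is then triangular. First $y$ solves a Dirichlet problem for a strongly elliptic system in~$\Ome$. Its traction then provides the Neumann datum on $\Gac$ for a Lam\'e system ($\beta>0$) or a Stokes system ($\beta=0$) in~$\Omf$. These problems are uniquely solvable for $s=0$ by Korn's inequality and the Lax-Milgram lemma. The case $s=2$ follows from the classical regularity theory \cite{ADN,BF}, supplemented by the Fourier transform away from the bodies when $\Omega=\R^3$.

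Only the exterior Stokes problem needs a comment. There we remove $h$ by subtracting $\na\Delta^{-1}h\in H^1(\R^3)$. The residual $F\in H^{-1}(\R^3)$ of the variational solution annihilates all fields which are solenoidal in~$\Omf$. It is therefore the gradient of $p\coloneqq\Delta^{-1}\dv F\in L^2+L^6$. Testing with $\na\Delta^{-1}g$, where $g\in L^2(\Ome)$, shows that $p=0$ in~$\Ome$.
\end{proof}

For $k\ge1$ we apply the lemma to \eqref{lev}, with
\[
(y,u,p)=(\eta^{(k)}|_{\Ome},\eta^{(k+1)}|_{\Omf},q^{(k)}),\qquad f=\rho\eta^{(k+2)}-u,\qquad G=G_k+K_k .
\]
Here $\zeta$ is the trace of $\eta^{(k)}$ from the fluid side, and $h=-\beta^{-1}(a:\na\eta^{(k)}+g_{k-1})$ if $\beta>0$, while $h=-g_k$ if $\beta=0$. We obtain
\begin{equation}\label{ell}
S_k\le C\bigl(S_{k-1}+X_{k+2}^{1/2}\bigr),
\end{equation}
where $C$ depends on $k$ and on an upper bound for $S_{k-1}[\xi]$.

\subsection{An ODE lemma}

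The next lemma will give a bound on $S_0$, which starts the induction in~\eqref{ell}.

\begin{lem}\label{L_ode}
Let $\Omega$ be bounded and $\beta\ge0$. There is $\sigma>0$ with the following property. Suppose that $(y,u,p)$ is smooth in time with values in $H^3(\Ome)\times H^3(\Omf)\times H^2(\Omf)$, that $u=0$ on $\p\Omega$, and that
\begin{equation}\label{qs}
\dv(A_0\na y+B_0\na u-pI+G)-u=f\ \text{ in }\Omega,\qquad y_t=u\ \text{ on }\Gac,\qquad\beta p_t+\dv u=h\ \text{ in }\Omf .
\end{equation}
Then $Z\coloneqq(y|_{\Gac},\beta p)$ satisfies, in $\mathcal X\coloneqq H^{5/2}(\Gac)\times H^2(\Omf)$,
\[
\|Z(t)\|_{\mathcal X}\lec\ee^{-2\sigma t}\|Z(0)\|_{\mathcal X}+\|Z(t)\|_{L^2}+\int_0^t\ee^{-2\sigma(t-s)}\bigl(\|f\|_1+\|G\|_2+\|h\|_2\bigr)\dd s .
\]
\end{lem}

\begin{proof}
If $\beta=0$, we drop the second component of $Z$ and of~$\mathcal X$. By Lemma~\ref{L_ell},
\[
Z'=(u|_{\Gac},h-\dv u)=\mathcal AZ+H,
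\]
where $\mathcal A$ is a bounded operator on $\mathcal X$ and $\|H\|_{\mathcal X}\lec\|f\|_1+\|G\|_2+\|h\|_2$.

We first show that $\lambda-\mathcal A$ is invertible if $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. Consider the equation $(\lambda-\mathcal A)Z=(\zeta,g)$, where $g=0$ if $\beta=0$. Extend $\zeta$ to an element of $H^3(\Omf)$ vanishing on~$\p\Omega$. Set $z\coloneqq y$ in $\Ome$ and $z\coloneqq(u+\zeta)/\lambda$ in~$\Omf$. The equation is then equivalent to finding $(z,p)\in V\times H^2(\Omf)$ with
\begin{equation}\label{res}
\dv\bigl((A_0+\lambda B_0)\na z-pI-B_0\na\zeta\bigr)-\lambda1_{\Omf}z=-\zeta,\qquad
\beta p+\dv z=\frac{g+\dv\zeta}\lambda\ \text{ in }\Omf .
\end{equation}
If $\beta>0$, we eliminate~$p$. If $\beta=0$, we note that the divergence maps $H^1_0(\Omega)$ onto~$L^2(\Omf)$. In both cases the associated sesquilinear form, multiplied by $\lambda^{-1/2}$, is coercive on $H^1_0(\Omega)$, since $\operatorname{Re}\lambda^{\pm1/2}>0$. Hence the operator in \eqref{res} is an isomorphism from $H^1_0\times L^2$ onto $H^{-1}\times L^2$.

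For the regularity, let $\Psi_s$, $s\in\R^2$, be the composition of the flows of two smooth vector fields tangent to $\Gac\cup\p\Omega$. The pair $(z,p)\circ\Psi_s$ solves a problem whose operator depends smoothly on $s$ and is invertible at $s=0$. The data in \eqref{res} belong to $\HH^2$, so their pullbacks are $C^2$ in $s$ with values in~$L^2$. Thus $s\mapsto z\circ\Psi_s$ is $C^2$ near $0$ with values in~$H^1$. Since the vector fields are arbitrary, $z|_{\Gac}\in H^{5/2}(\Gac)$. Regularity for the Dirichlet problems on the two sides of $\Gac$ now gives $(z,p)\in V\times H^2$.

Next, $\mathcal A$ is a Fredholm operator. Indeed, the equation $\mathcal AZ=(\zeta,g)$ prescribes $u|_{\Gac}$ and $\dv u$. Under one flux condition, this Stokes problem determines $u$, and it determines $p$ up to a constant. Under six further conditions for each body, the traction problem in $\Ome$ determines $y$ up to infinitesimal rigid motions. So the kernel has finite dimension and the range has finite codimension.

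By the analytic Fredholm theory \cite[Section~IV.5]{K}, the point $0$ is at worst an isolated point of the spectrum, with a Riesz projection $\Pi$ of finite rank. The rest of the spectrum is a compact subset of $\{\operatorname{Re}\lambda<0\}$. Hence $\|\ee^{t\mathcal A}(1-\Pi)\|\lec\ee^{-2\sigma t}$ for some $\sigma>0$, and Duhamel's formula bounds $(1-\Pi)Z$. Finally, $\|\Pi Z\|_{\mathcal X}\lec\|\Pi Z\|_{L^2}\lec\|Z\|_{L^2}+\|(1-\Pi)Z\|_{\mathcal X}$.
\end{proof}

\section{Proof of the main result}\label{sec_main}

In this section one of the cases (a)--(c) holds and $\xi=\eta$. We consider a smooth solution of \eqref{sys} on $[0,T]$, with data as in Theorem~\ref{T01}, such that $\|\na w\|_2+S_0\le\gamma$. The proof rests on three estimates.

First, in Section~\ref{sec_low} we bound the lowest order energy:
\begin{equation}\label{K1}
\begin{aligned}
e_0&\lec e_1&&\text{in case (a)},\\
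e_0(t)&\lec\frac{e_1(t)}{r^2}+r^3\Bigl(\eps+\int_0^t(r+\|\na w\|)e_1^{1/2}\Bigr)^2&&\text{in cases (b), (c), for }0<r\le1 .
\end{aligned}
\end{equation}
We also show there that $\|\na\eta^T\na\eta-I\|_{2,\ee}\lec S_2$. Second, in Section~\ref{sec_norms} we prove that, for some $\sigma>0$,
\begin{equation}\label{K2}
S_k(t)\lec\ee^{-\sigma t}S_0(0)+X_{k+2}^{1/2}(t)+\int_0^t\ee^{-\sigma(t-s)}X_3^{1/2}(s)\,\dd s
\end{equation}
whenever $k\ge1$ and $X_{k+2}(t)\le1$. Third, in Sections~\ref{sec_pressure} and~\ref{sec_diss} we find constants $1\ge\gamma_3\ge\gamma_4\ge\dots>0$ such that, for $n\ge3$,
\begin{equation}\label{K3}
E_n(t)+\int_\tau^tX_{n-2}\le C_nE_n(\tau)\qquad\text{if}\quad\sup_{[\tau,t]}S_{\ell(n)}+\int_\tau^tS_{\ell(n)}\le\gamma_n .
\end{equation}

Let us deduce global existence and \eqref{dec1}--\eqref{dec2} from these. Note that $\ell(18)=10$. By Proposition~\ref{P_loc} below, a smooth solution exists for a short time, and for small $T$ it satisfies
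\begin{equation}\label{boot}
\sup_{[0,T]}\bigl(\|\na w\|_2+S_{10}\bigr)+\int_0^T\bigl(S_{10}+e_1^{1/2}\bigr)\le\eps^{1/2}.
\end{equation}
Take any $T$ for which \eqref{boot} holds. If $\eps_0$ is small, then \eqref{K3} applies on $[0,T]$ for $3\le n\le18$. In particular $E_{18}+\int_0^Te_1\lec\eps^2$. By this and \eqref{boot}, the integral in \eqref{K1} is at most $C(rt^{1/2}+1)\eps$.

Let $L\ge1$, $t\in[L,T]$, and $n\in\{14,16\}$. We average \eqref{K3} over $\tau\in[t/2,t]$, use \eqref{K1} with $r^2=L/t$, and apply \eqref{K3} again. In all three cases this gives
\[
E_n(t)\le\frac Ct\int_{t/2}^t(e_0+X_n)\le\frac CLE_n(t/2)+\frac CtE_{n+2}(t/2)+CL^{5/2}\eps^2t^{-3/2}.
\]
Fix $L$ so that $C/L\le1/8$. Induction over dyadic intervals yields first $E_{16}\lec\eps^2(1+t)^{-1}$ and then $E_{14}\lec\eps^2(1+t)^{-3/2}$. By \eqref{K3}, also $\int_t^TX_{12}\lec\eps^2(1+t)^{-3/2}$. The Cauchy-Schwarz inequality on dyadic intervals gives $\int_t^TX_{12}^{1/2}\lec\eps(1+t)^{-1/4}$. Hence, by \eqref{K2},
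\begin{equation}\label{final}
E_{14}^{1/2}(t)+S_{10}(t)\lec\eps(1+t)^{-3/4},\qquad\int_t^T\bigl(S_{10}+e_1^{1/2}\bigr)\lec\eps(1+t)^{-1/4}.
\end{equation}

Since $\|v\|_{L^\infty}+\|\na v\|_2\lec S_1$, the left-hand side of \eqref{boot} is at most $C\eps\le\eps^{1/2}/2$. Moreover, the state at time $T$ is a compatible datum with $\kappa_6\lec\eps$. Proposition~\ref{P_loc} and a continuity argument now show that the solution is global and unique, and that \eqref{final} holds with $T=\infty$. This gives \eqref{dec1} and~\eqref{dec2}. In the limit we have $\na\eta_\infty^T\na\eta_\infty=I$ in $\Ome$ and $\det\na\eta_\infty=1$ in $\Omf$, so $\eta_\infty$ is as claimed. The last two assertions of Theorem~\ref{T01} are proved in Section~\ref{sec_rates}.

We fix some notation for the rest of this section. In case (a), let $\OO\coloneqq\Omega$ and $\chi\coloneqq1$. In cases (b) and (c), let $\OO$ be a ball centered at $0$ containing $\overline{\Ome}$, let $\chi\in C_c^\infty(\OO)$ equal $1$ near $\overline{\Ome}\cup\{0\}$, and set
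\[
\psi\coloneqq-\frac{1-\chi}{4\pi|x|}.
\]
The set $\Of\coloneqq\OO\cap\Omf$ is connected, and $\Delta\psi\in C_c^\infty(\Of)$ has integral~$1$.

\subsection{The lowest order energy}\label{sec_low}

As in \cite{KO2}, the displacement has to be normalized, and here we remove a rigid motion. Let $R_i(t)$ be the rotation in the polar decomposition of $\fint_{\Omega_i}\na\eta$, and set
\[
\ww\coloneqq R_i^T\Bigl(\eta-\fint_{\Omega_i}\eta\Bigr)-\Bigl(x-\fint_{\Omega_i}x\Bigr)\qquad\text{in }\Omega_i .
\]
Then $\na\eta=R_i(I+\na\ww)$ and $|R_i-I|+\|\ww\|_{3,\ee}\lec\gamma$. Both $\ww$ and the antisymmetric part of $\na\ww$ have mean zero on~$\Omega_i$. By frame indifference, $\Sigma=R_iDW_i(I+\na\ww)$, and so $\|\Sigma-A_0\na\ww\|_s\lec\gamma\|\ww\|_{s+1,\ee}$ for $s=0,2$. Korn's inequality gives
\begin{equation}\label{equiv}
\|\ww\|_{1,\ee}^2\sim\ip\Sigma{\na\ww}\sim\|\Sigma\|^2\sim\sum_i\int_{\Omega_i}W_i(\na\eta).
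\end{equation}
The $H^3$ estimate for the traction problem in $\Ome$, with the traction supplied by the fluid, gives
\begin{equation}\label{ww3}
\|\na\eta^T\na\eta-I\|_{2,\ee}\lec\|\ww\|_{3,\ee}\lec\|v_t\|_{1,\ee}+S_0\lec S_2 .
\end{equation}
If $\phi\in H^1_0(\Omega)$ equals $\ww$ in $\Ome$, then testing \eqref{sys} yields
\begin{equation}\label{test0}
\ip\Sigma{\na\ww}-\ip q{\dv\phi}=-\ip{\rho v_t}\phi-\ip{B\na v-q(a-I)}{\na\phi}\lec\bigl(e_1^{1/2}+\gamma\|q\|_*\bigr)\|\phi\|_1 .
\end{equation}

\emph{Case (a).} We have $\int_\Omega(J-1)=0$. Also, $J-1=\dv\ww+O(|\na\ww|^2)$ in $\Ome$ and $J-1=-\beta q+O(q^2)$ in~$\Omf$. Hence the constant
\[
c\coloneqq\frac1{|\Omf|}\Bigl(\beta\int_{\Omf}q-\int_{\Ome}\dv\ww\Bigr)
\]
satisfies $|c|\lec\gamma(\|\Sigma\|+\|q\|)$. Using the Bogovski\u\i\ operator in $\Omf$ \cite[Chapter~III]{G}, we choose $\phi$ with $\dv\phi=c-\beta q$ in $\Omf$ and $\|\phi\|_1\lec\|\Sigma\|+\|q\|$. Then \eqref{equiv} and \eqref{test0} give $\|\Sigma\|^2+\|q\|^2\lec e_1$. Together with the Poincar\'e inequality for $v$, this proves~\eqref{K1}.

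\emph{Cases (b) and (c).} Now we choose $\phi$ solenoidal in $\Omf$, with $\|\phi\|_1\lec\|\Sigma\|$. To do so, we extend $\ww$ with support in $\OO$, add a multiple of $\na\psi$ to carry the flux, and make a Bogovski\u\i\ correction in~$\Of$. By \eqref{necas}, $\|q\|_*\lec e_1^{1/2}+\|\Sigma\|$. Thus \eqref{test0} gives
\begin{equation}\label{Sig}
\|\Sigma\|+\|q\|_*\lec e_1^{1/2}.
\end{equation}
Since $\na q=\dv(\Sigma+B\na v-q(a-I))-\rho v_t$ in $\R^3$, it follows that
\begin{equation}\label{high}
\|(1-P_r)v\|+\|(1-P_r)q\|\lec r^{-1}e_1^{1/2}.
\end{equation}

For the low frequencies we use the momentum $m\coloneqq\rho v$. The field $b\coloneqq m/\rho_\ff-v$ is supported in the bodies, and $\|b\|_{L^1}\lec e_1^{1/2}$. In $\R^3$ we have
\begin{equation}\label{mom}
m_t-\rho_\ff^{-1}\dv\mathbb S(\na m)+\na q=\dv(N_1+N_2),
\end{equation}
where
\[
N_1\coloneqq\Sigma-1_{\Ome}\mathbb S(\na v)-\mathbb S(\na b),\qquad N_2\coloneqq(B-B_0)\na v-q(a-I),
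\]
and $\na m$, $\na b$, and $\na q$ are distributional gradients. By \eqref{Sig} and Bernstein's inequality,
\begin{equation}\label{src}
\|P_r\dv N_1\|\lec r^{5/2}e_1^{1/2},\qquad
\|P_r\dv N_2\|\lec r^{3/2}\|N_2\|_{L^1+L^{3/2}}\lec r^{3/2}\|\na w\|e_1^{1/2}.
\end{equation}
Let $\Lambda\coloneqq r^{3/2}\bigl(\eps+\int_0^t(r+\|\na w\|)e_1^{1/2}\bigr)$.

In case (c), applying $\mathbb P$ to \eqref{mom} gives a heat equation for $\mathbb Pm$, so that $\|P_r\mathbb Pm\|\lec\Lambda$. Since $\dv v=(I-a):\na v$ in $\Omf$, we also have $\|P_r(1-\mathbb P)v\|\lec\|\dv v\|_{L^1}\lec e_1^{1/2}$.

In case (b), let $d\coloneqq1_{\Ome}(J-1)$ and $\theta\coloneqq\beta q-d$. Then $\|d\|_{L^1}\lec e_1^{1/2}$ by \eqref{equiv} and~\eqref{Sig}. Writing $a=\cof\na\eta$ in $\Ome$ for the moment, we have
\[
\theta_t+\rho_\ff^{-1}\dv m=(I-a):\na v+\dv b\qquad\text{in }\R^3 .
\]
We substitute $\na q=\beta^{-1}(\na\theta+\na d)$ into \eqref{mom} and regard $\na d$ as a source. The result is the linearized compressible Navier-Stokes system for $(\theta,m)$, whose free evolution does not increase $\beta^{-1}\|P_r\theta\|^2+\rho_\ff^{-1}\|P_rm\|^2$. The new sources obey the bounds in \eqref{src}, and thus $\|P_r\theta\|+\|P_rm\|\lec\Lambda$.

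In both cases we obtain $\|P_rv\|+\beta\|P_rq\|\lec\Lambda+e_1^{1/2}$. With \eqref{Sig} and \eqref{high}, this proves~\eqref{K1}.

\subsection{Bounding the higher norms by the energy}\label{sec_norms}

Here we prove~\eqref{K2}. Let
\[
\Xi\coloneqq\|v\|_{H^{5/2}(\Gac)}+\beta\|q_t\|_{2,\ff},
\]
and note that $\Xi\lec S_0$ by~\eqref{lin}. We use the Stokes estimate
\[
\|\na v\|_{2,\ff}+\|\na q\|_{1,\ff}\lec\|\mu\Delta v-\na q\|_{1,\ff}+\|\dv v\|_{2,\ff}+\|v\|_{H^{5/2}(\p\Omf)}+\|\na v\|_\ff,
\]
which holds in bounded and in exterior domains; see \cite[Section~4]{MN} or \cite[Chapters~IV--V]{G}. By \eqref{sys}, \eqref{prod0}, and \eqref{coef}, the first term on the right-hand side is at most $C(\|v_t\|_1+\|\dv v\|_{2,\ff}+\gamma S_0)$. Moreover, $\dv v=-\beta q_t+(I-a):\na v$ in~$\Omf$. Finally, $\|q\|_{L^6}\lec\|\na q\|_\ff+e_1^{1/2}$ by the Sobolev inequality and, in case (a), by~\eqref{K1}. Absorbing $\gamma S_0$ and using \eqref{ell} with $k=1$, we get
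\begin{equation}\label{S1}
S_1\lec\Xi+X_3^{1/2}.
\end{equation}

To estimate $\Xi$, we write \eqref{lev} for $k=1$ as
\begin{equation}\label{lev1}
\dv(A_0\na v+B_0\na v_t-q_tI+G)=\rho v_{tt},\qquad\beta q_{tt}+\dv v_t=h\ \text{ in }\Omf,
\end{equation}
where $\|G\|_2+\|h\|_2\lec\gamma S_1$. The triple $(y,u,p)=(v,\chi v_t,\chi q_t)$ then solves \eqref{qs} in~$\OO$. The norms of its sources are bounded by a multiple of
\[
\mathcal R\coloneqq\gamma S_1+X_3^{1/2}+\|v_t\|_{2,\ff}+\|q_t\|_{H^1(\Of)}.
\]
By \eqref{necas} and \eqref{lev}, $\|q_t\|_*\lec X_2^{1/2}+\gamma S_0$. Interpolation and \eqref{S1} therefore give, for each $\delta>0$,
\begin{equation}\label{RR}
\mathcal R\le(\delta+C_\delta\gamma)\Xi+C_\delta X_3^{1/2}.
\end{equation}

In case (b) we also need to treat $(u,p)=(1-\chi)(v_t,q_t)$. By \eqref{lev1}, this pair solves
\[
\dv\mathbb S(\na u)-\na p=f_1,\qquad\beta p_t+\dv u=h_1\qquad\text{in }\R^3,
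\]
with $\|f_1\|_{H^1}+\|h_1\|_{H^2}\lec\mathcal R$. Let $\nu\coloneqq2\mu+\mu'>0$. Applying $1-\mathbb P$ to the first equation and eliminating $\dv u$, we arrive at the damped ODE
\[
\nu\beta\,\p_t\na p+\na p=\nu\na h_1-(1-\mathbb P)f_1\qquad\text{in }H^1(\R^3).
\]

We combine this ODE with Lemma~\ref{L_ode} in $\OO$, decreasing $\sigma$ if necessary. Since $\|v\|_{L^2(\Gac)}+\beta\|q_t\|\lec e_1^{1/2}$, we obtain in all three cases
\[
\Xi(t)\lec\ee^{-2\sigma t}\Xi(0)+e_1^{1/2}(t)+\int_0^t\ee^{-2\sigma(t-s)}\mathcal R(s)\,\dd s .
\]
Now we insert \eqref{RR}, choose first $\delta$ and then $\gamma$ small, and apply Gronwall's inequality. By \eqref{S1} this gives \eqref{K2} for $k=1$. The other values of $k$ follow by induction from~\eqref{ell}.

\subsection{The bound on the pressure near the bodies}\label{sec_pressure}

Fix $n\ge3$, and assume that $S\coloneqq S_{\ell(n)}\le1$. Then \eqref{prod} holds with $\mathcal N^2\lec E_n$. We claim that
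\begin{equation}\label{press}
\|\TT_k\|_{L^2(\Of)}\lec\Theta\coloneqq D_n^{1/2}+SE_n^{1/2},\qquad1\le k\le n-1 .
\end{equation}
Only the term $q^{(k)}a$ needs attention. If $\beta>0$, then $\beta q^{(k)}=-a:\na\eta^{(k)}-g_{k-1}$, and so $\|q^{(k)}\|\lec\Theta$.

In case (c), we have $\|\eta^{(k+2)}\|_{L^6(\Omf)}\lec D_n^{1/2}$ by~\eqref{korn}. Thus \eqref{lev} and Ne\v cas' inequality in $\Of$ give
\begin{equation}\label{osc}
\Bigl\|q^{(k)}-\fint_{\Of}q^{(k)}\Bigr\|_{L^2(\Of)}\lec\Theta+\gamma\|q^{(k)}\|_{L^2(\Of)}.
\end{equation}
To control the average we test \eqref{lev} with $\phi\coloneqq(\na\eta)\na\psi\in H^1(\R^3)$, a flow from the bodies to infinity which vanishes near~$\Ome$. In the fluid we have $a=\cof\na\eta$ and $a^T\na\eta=I$. The Piola identity thus gives $a:\na\phi=\dv(a^T\phi)=\Delta\psi$, and hence
\[
\ip{q^{(k)}}{\Delta\psi}=\rho_\ff\ip{\eta^{(k+2)}}\phi+\ip{B\na\eta^{(k+1)}+K_k}{\na\phi}.
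\]
The last term is $O(\Theta)$. For the first we use $\dv(a^T\eta^{(k+2)})=-g_{k+1}$ to write
\[
\ip{\eta^{(k+2)}}\phi=\ip{\eta^{(k+2)}}{(\na\eta-a)\na\psi}+\ip{g_{k+1}}\psi .
\]
In absolute value this is at most
\[
\|\eta^{(k+2)}\|_{L^6(\Omf)}\|\na\eta-a\|_\ff\|\na\psi\|_{L^3}+\|g_{k+1}\|_{L^1}\|\psi\|_{L^\infty}\lec\Theta .
\]
Since $\int\Delta\psi=1$, we conclude from \eqref{osc} that $\|q^{(k)}\|_{L^2(\Of)}\lec\Theta$, which proves~\eqref{press}.

\subsection{Transfer of dissipation to the bodies}\label{sec_diss}

We now prove~\eqref{K3}. The physical energy
\[
I_0\coloneqq\frac12\|\rho^{1/2}v\|^2+\sum_i\int_{\Omega_i}W_i(\na\eta)+\frac\beta2\|q\|^2
\]
satisfies $I_0'+\ip{B\na v}{\na v}=0$, and $I_0\sim e_0$ by~\eqref{equiv}. Set $\mathcal F\coloneqq I_0+\dots+I_n+\delta D_{n-1}$. Since $|D_{n-1}'|\le2D_n$, we can fix $\delta>0$, independently of $n$, so that $\delta D_{n-1}'$ is absorbed by the viscous terms in~\eqref{enid}. If $\gamma$ is small compared with $\delta$, and $S\le\gamma_n$ with $\gamma_n$ small, then \eqref{korn}, \eqref{enid}, and \eqref{prod} yield
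\begin{equation}\label{energy}
\mathcal F\sim E_n,\qquad\mathcal F'+\frac1CD_n\le CSE_n .
\end{equation}

It remains to find a function $\mathcal M(t)$ such that
\begin{equation}\label{mor}
|\mathcal M|\lec E_n,\qquad\mathcal M'+X_{n-2}\lec D_n+SE_n .
\end{equation}
Indeed, adding a small multiple of \eqref{mor} to \eqref{energy} and applying Gronwall's inequality gives~\eqref{K3}. We write $f\preceq g$ if $\mathcal M'+f\lec g+D_n+SE_n$ for some $\mathcal M$ with $|\mathcal M|\lec E_n$. This relation is transitive, and \eqref{mor} says that $X_{n-2}\preceq0$.

The main step is the estimate
\begin{equation}\label{obs}
\|\eta^{(k)}\|_\ee^2\preceq0,\qquad1\le k\le n-1 .
\end{equation}
Fix a body $\Omega_i$, and let $\chi_i\in C_c^\infty(\OO)$ equal $1$ near $\overline{\Omega_i}$ and $0$ near the other bodies. Set $z\coloneqq\chi_i\eta^{(k)}\in H^1(\R^3)$ and $\overline A(t)\coloneqq D^2W_i(R_i(t))$. The tensor $\overline A$ does not depend on $x$, and we use it on all of~$\R^3$. By \eqref{lev},
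\[
\rho_iz_{tt}-\dv(\overline A\na z)=f+\dv G\qquad\text{in }\R^3,
\]
where
\[
f\coloneqq(\rho_i-\rho)\chi_i\eta^{(k+2)}-\TT_k\na\chi_i,\qquad G\coloneqq\chi_i\TT_k-\overline A\na z .
\]
In $\Omega_i$ we have $f=0$ and $G=(A-\overline A)\na\eta^{(k)}+G_k$, where $|A-\overline A|\lec S$ by~\eqref{ww3}. Outside $\Omega_i$ both $f$ and $G$ vanish except in $\Of$, where \eqref{korn} and \eqref{press} apply. Hence $\|f\|+\|G\|\lec\Theta$.

Denote the Radon transform by $z^\sharp(s,\omega)\coloneqq\int_{x\cdot\omega=s}z$, where $s\in\R$ and $|\omega|=1$. It satisfies
\[
(\p_jz)^\sharp=\omega_j\p_sz^\sharp,\qquad\iint|\p_sz^\sharp|^2\,\dd s\,\dd\omega=8\pi^2\|z\|^2,
\]
by the Fourier slice theorem and Plancherel's identity. All our functions are supported in $\OO$, so their transforms vanish outside a fixed bounded range of~$s$. In particular $\|f^\sharp\|_{L^2}\lec\|\p_sf^\sharp\|_{L^2}$. The function $U\coloneqq z^\sharp$ therefore solves
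\[
\rho_iU_{tt}-\mathbb A(t,\omega)U_{ss}=H,\qquad\|H\|_{L^2}\lec\|f\|+\|G\|\lec\Theta .
\]
Here $\mathbb A$ is the symmetric matrix defined by $\mathbb Ay\cdot y=\overline A(y\otimes\omega):(y\otimes\omega)$. By \eqref{W},
\[
\mathbb Ay\cdot y\ge c\,|\sym(R_i^Ty\otimes\omega)|^2\ge\frac c2|y|^2 .
\]
Since $z\in H^1$, we have $U_{ss}\in L^2$. Multiplying the equation by $sU_s$ and integrating in $s$ and $\omega$, we get
\[
\frac{\dd}{\dd t}\iint\rho_i\,s\,U_t\cdot U_s+\frac12\iint\bigl(\rho_i|U_t|^2+\mathbb AU_s\cdot U_s\bigr)=\iint sH\cdot U_s\lec\Theta\|z\| .
\]
The differentiated integral is $O(\|z_t\|\|z\|)=O(E_n)$, and the second integral controls~$\|z\|^2$. This proves~\eqref{obs}.

Now let $1\le k\le n-2$. Testing \eqref{lev} with $\chi\eta^{(k)}$ gives
\[
\frac{\dd}{\dd t}\ip{\rho\chi\eta^{(k+1)}}{\eta^{(k)}}+\ip{A\na\eta^{(k)}+G_k}{\na\eta^{(k)}}
=\ip{\rho\chi\eta^{(k+1)}}{\eta^{(k+1)}}-\int_{\Of}\TT_k:\na(\chi\eta^{(k)}).
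\]
By \eqref{korn}, \eqref{prod}, \eqref{press}, and \eqref{obs}, we get $\|\na\eta^{(k)}\|^2\preceq\|\eta^{(k+1)}\|_\ee^2\preceq0$. Testing with $\eta^{(k)}$ instead gives
\[
\|\rho^{1/2}\eta^{(k+1)}\|^2-\frac{\dd}{\dd t}\ip{\rho\eta^{(k+1)}}{\eta^{(k)}}
=\ip{\TT_k+q^{(k)}a}{\na\eta^{(k)}}+\ip{q^{(k)}}{\beta q^{(k)}+g_{k-1}}.
\]
By \eqref{prod} and $\beta\|q^{(k)}\|^2\lec\Theta^2$, this shows that $\|\eta^{(k+1)}\|^2\preceq\|\na\eta^{(k)}\|^2\preceq0$. Summing over $k$, we obtain \eqref{mor}, and hence~\eqref{K3}.

\subsection{The decay rates}\label{sec_rates}

Consider case (a). Suppose that the condition in \eqref{K3} holds at a level $n\ge18$ for all sufficiently large~$\tau$, as it does for $n=18$. It then also holds at all lower levels. By \eqref{K1} and \eqref{K3}, for $3\le k\le n-2$ and large $t$,
\[
E_k(t)\lec\frac1t\int_{t/2}^tX_k\lec\frac1tE_{k+2}(t/2).
\]
Thus $E_{n-2j}=O(t^{-j})$ whenever $n-2j\ge3$. Since $\ell(n+1)+2\le n-6$, the estimate \eqref{K2} gives $S_{\ell(n+1)}=O(t^{-3/2})$. So the condition in \eqref{K3} holds at the level $n+1$ for large~$\tau$. By induction it holds at every level. Consequently every $E_k$ and every $S_k$ decays faster than any power of $t$, which gives the claim for case~(a).

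Consider cases (b) and (c). For $F\in L^1+L^{3/2}$ we have $r^{-3/2}\|P_r\dv F\|\to0$ as $r\to0$, by Bernstein's inequality and the density of~$L^1$. By \eqref{final}, \eqref{src}, and dominated convergence,
\[
\int_0^\infty\|P_r\dv(N_1+N_2)\|\,\dd t=o(r^{3/2}).
\]
We apply $\mathbb P$ to \eqref{mom} and take $r=t^{-1/2}$. Duhamel's formula gives
\[
\|P_r\mathbb Pm(t)\|\ge\ee^{-\mu/\rho_\ff}\|P_r\mathbb P(\rho w_1)\|-o(r^{3/2}).
\]
If $w_1\in L^1$ and $\int\rho w_1\ne0$, then the Fourier transform of $\rho w_1$ is continuous and nonzero at the origin. Hence $\|P_r\mathbb P(\rho w_1)\|\ge cr^{3/2}$ for some $c>0$ and all small~$r$. This completes the proof of Theorem~\ref{T01}.

\section{Construction of local solutions}\label{sec_local}

We construct solutions in the class used above by iterating \eqref{lin}. The combination of time derivatives and elliptic estimates follows the classical scheme of~\cite{DH}; see also~\cite{BG2}.

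\begin{prop}\label{P_loc}
There is $\eps_1>0$ such that compatible data with $\kappa_6\le\eps_1$ generate a smooth solution of \eqref{sys} on $[0,1]$ with $\|\na w\|_2\le\gamma/2$. Any smooth solution with the same $w_0$ and $w_1$ coincides with it as long as both are defined.
\end{prop}

We call $\xi$ \emph{admissible} if $\xi-\mathrm{id}\in C^\infty([0,1];V)$ satisfies \eqref{gam} and has the derivatives $w_j$ at $t=0$. We look for solutions of \eqref{lin} with $\Sigma(0)=DW_i(I+\na w_0)$ and with the derivatives $w_j$, $q_j$ at $t=0$. For admissible $\xi$, these values satisfy \eqref{lin} to infinite order at $t=0$.

\subsection{The linear problem}

Set $Y_n(t)\coloneqq\sup_{[0,t]}X_n+\int_0^tD_n$ for $n\ge1$, and $Y_0\coloneqq0$. Define $Y_n[\xi]$ in the same way. We claim that a smooth solution satisfies, for $t\in[0,1]$,
\begin{equation}\label{loc}
Y_n(t)\le\frac14Y_n[\xi](t)+C\Bigl(\kappa_n^2+Y_{n-1}(t)+Y_{n-1}[\xi](t)+\int_0^t\bigl(Y_n+Y_n[\xi]\bigr)\Bigr),
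\end{equation}
where $C$ depends on $n$ and on a bound for $S_{\ell(n)}+S_{\ell(n)}[\xi]$ on~$[0,t]$.

To prove this, we integrate \eqref{enid} with $k=n$ and add $D_{n-1}(t)$ to both sides, so that \eqref{korn} applies. By \eqref{prod}, the right-hand side of \eqref{enid} is at most $\delta(D_n+D_n[\xi])+C_\delta\mathcal N^2$. For the last two terms of $I_n$ we use
\[
\|G_n\|^2\lec X_{n-1}+X_{n-1}[\xi],\qquad|\ip{q^{(n-1)}}{g_n}|\le\delta\mathcal N^2+C_\delta\bigl(D_{n-1}+D_{n-1}[\xi]\bigr).
\]
The first bound holds because $G_1=0$ and $G_n$ contains only factors of weight at most $n-1$. Finally,
\[
\|\Sigma(t)\|^2\lec\kappa_0^2+\int_0^tX_1,\qquad D_{n-1}(t)\le C\kappa_n^2+\int_0^t\bigl(\delta'D_n+C_{\delta'}X_n\bigr),
\]
and the second inequality also holds for~$\xi$. Choosing $\delta$ and then $\delta'$ small gives~\eqref{loc}.

Next we show that a smooth solution exists for each admissible~$\xi$. By Borel's lemma there is a pair $(w^*,q^*)\in C^\infty([0,1];V\times Q)$ with the derivatives $w_j$, $q_j$ at $t=0$. We may also require that $q^*$ be smooth with values in $L^2$ if $\beta>0$, and that $\dv w^*$ be smooth with values in $L^1(\Omf)$ if $\beta=0$. Indeed, the prescribed derivatives lie in these spaces, by the second equation in~\eqref{sys}. Subtracting this pair, we reduce to \eqref{lin} with zero data and with smooth sources which vanish to infinite order at $t=0$. The source in the first equation takes values in~$H^{-1}(\Omega)$. The source in the third takes values in $L^2$, and also in $L^1$ if $\beta=0$.

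For $\beta>0$ we use a Galerkin approximation of $v$ in $H^1_0(\Omega)$, and we recover $\Sigma$ and $q$ by integration in time. The approximations vanish to infinite order at $t=0$ and satisfy \eqref{enid} with sources. Writing the first source as $f+\dv G$, we add the time derivatives of $G$ to $G_k$ and $K_k$, and pair those of $f$ with~$\eta^{(k+1)}$. The other source is included in~$g_k$. We now repeat the proof of \eqref{loc}, estimating every factor involving the given map $\xi$ in~$\HH^2$. In place of \eqref{necas} we use $\|q^{(k-1)}\|\le\int_0^t\|q^{(k)}\|$ and the term $\beta\|q^{(k)}\|^2$ in~$I_k$. Gronwall's inequality and induction on $n$ bound every~$Y_n$. In the limit we obtain a solution $(v,q)\in C^\infty([0,1];H^1_0\times L^2)$.

For $\beta=0$ we first solve the reduced problem with $\beta$ replaced by $\beta'\in(0,1]$. The inequality \eqref{necas} applies to these solutions, so the same estimates hold uniformly in~$\beta'$. Letting $\beta'\to0$, we obtain a solution in $C^\infty([0,1];H^1_0\times Q_0)$.

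It remains to prove spatial regularity. We return to the original unknowns and regard $f\coloneqq\rho v_{tt}-1_{\Omf}v_t\in C^\infty([0,1];\HH^1)$ as given. Apply Lemma~\ref{L_ell} as in the proof of \eqref{ell}, with $k=1$. It expresses $(v|_{\Ome},v_t|_{\Omf},q_t)$ as a bounded affine function of $(v|_{\Omf},q)$, which depends smoothly on time. So $(v|_{\Omf},q)$ solves a linear ODE which is well posed in $H^{s+1}(\Omf)\times Q_s$ for both $s=0$ and $s=2$. The initial value lies in the smaller space. By uniqueness in the larger one, $(v,q)\in C^\infty([0,1];V\times Q)$.

\subsection{Proof of Proposition~\ref{P_loc}}

By Borel's lemma there is an admissible map $\eta^0$ with $\|\p_t^k\eta^0\|_3\lec\eps_1$ for $1\le k\le7$; we add to the Taylor polynomial of degree $7$ a remainder which is small in~$C^7([0,1];V)$. Given $\eta^j$, let $(\eta^{j+1},q^{j+1})$ solve \eqref{lin} with $\xi=\eta^j$.

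We show by induction that all iterates satisfy $S_4\le1$ and $\|\na\eta^j-I\|_2\le\gamma/2$ on~$[0,1]$. Suppose that this holds up to $\eta^j$, and let $[0,t_*]$ be the largest interval on which $S_4\le1$ for~$\eta^{j+1}$. Since $\ell(6)=4$, the estimate \eqref{loc} holds there for $n\le6$, with fixed constants. We take the maximum over the iterates up to $\eta^{j+1}$ and absorb the term with the factor~$1/4$. Gronwall's inequality for $n=1,\dots,6$ then gives $Y_6\lec\eps_1^2$. Next, $S_0(t)\le S_0(0)+\int_0^tS_1$. Thus \eqref{ell} and Gronwall's inequality give $S_0\lec\eps_1$, and then $S_4\lec\eps_1$. For small $\eps_1$ it follows that $t_*=1$ and that $\|\na\eta^{j+1}-I\|_2\le\gamma/2$.

For $n\ge7$ we have $\ell(n)+2\le n-1$. By \eqref{ell}, a bound on $Y_{n-1}$ which is uniform in $j$ gives such a bound on $S_{\ell(n)}$, and by \eqref{loc} it then gives one on~$Y_n$. Hence the iterates are bounded in $C^k([0,1];V\times Q)$ for every~$k$.

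Now let $(\tilde\eta,\tilde q,\tilde\Sigma)$ be the difference of the solutions corresponding to two such maps, and let $\tilde\xi$ be the difference of the maps. Then $(\tilde\eta,\tilde q)$ solves \eqref{lev} with $k=1$ and with new terms $G$, $K$, and~$g$. These are sums of products in which one factor is $\na\tilde\xi$, $\na\tilde\xi_t$, $\na\tilde\eta_t$, or $\tilde q$, while the rest is bounded in $\HH^2$ or~$Q$. Only $\na\tilde\xi$ occurs in $G$, and $\tilde q$ occurs only in~$K$. By \eqref{necas},
\[
\|\tilde q\|_*^2\lec X_1[\tilde\eta]+\|\tilde\Sigma\|^2+\|\na\tilde\xi\|^2,\qquad\text{and}\qquad
\|\tilde\Sigma\|^2+\|\na\tilde\xi\|^2\lec\int_0^t\bigl(X_1[\tilde\eta]+X_1[\tilde\xi]\bigr).
\]
The proof of \eqref{loc} therefore gives
\begin{equation}\label{contr}
Y_1[\tilde\eta](t)\le\frac14Y_1[\tilde\xi](t)+C\int_0^t\bigl(Y_1[\tilde\eta]+Y_1[\tilde\xi]\bigr).
\end{equation}
For large $L$, this is a contraction in the norm $(\sup_t\ee^{-Lt}Y_1(t))^{1/2}$. By interpolation with the uniform bounds, $\eta^j-\mathrm{id}$ converges in $C^k([0,1];\HH^s)$ for all $k$ and all $s<3$. A subsequence of $q^j$ converges weakly, together with all its time derivatives. The limit belongs to $C^\infty([0,1];V\times Q)$ and solves \eqref{lin} with $\xi=\eta$. Integrating the equations for $\Sigma$ and $q$ in time, we recover~\eqref{sys}.

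For the uniqueness, we first note that $w_0$ and $w_1$ determine $w_2$, $q_0$, and~$\beta q_1$. This is immediate if $\beta>0$. If $\beta=0$, the differences satisfy $\rho\tilde w_2=-\dv(\tilde q_0a)$ in $\Omega$ and $a:\na\tilde w_2=0$ in~$\Omf$. Testing with $\tilde w_2$ and using \eqref{necas}, we see that they vanish. Hence \eqref{contr} applies to the difference of two solutions, with $\tilde\xi=\tilde\eta$, as long as both satisfy~\eqref{gam}. Gronwall's inequality and a continuity argument finish the proof. \qed

\end{document}
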